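\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\G{\mathbb{G}}
\def\B{\mathcal{B}}
\def\ii{\mathrm{i}}

\title{Absence of quasi-local conservation laws in anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Theories of heat transport assume that an anharmonic crystal conserves no extensive quantity other than its energy and, in the absence of pinning, its momentum. We prove this for all analytic quasi-local quantities of nearest-neighbor lattices, in every dimension and for arbitrary analytic potentials with a stable harmonic part. The only exceptions are the harmonic lattices and the unpinned Toda chain. In particular, the $\phi^4$ lattices and the pinned Toda chain conserve only their energy. These results follow from a criterion which applies to every finite-range crystal with irreducible Bloch variety: one non-zero scattering amplitude, at real or complex wave numbers, excludes all further conserved quantities with square-summable Taylor coefficients.
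\end{abstract}

\paragraph*{Keywords:} anharmonic crystals, quasi-local conserved quantities, non-integrability, scattering amplitudes, collisional invariants

\paragraph*{MSC 2020:} 37K60, 37J30, 82C05

\tableofcontents

\section{Introduction and summary}\label{sec:intro}
The conservation laws of an infinite lattice of oscillators determine its hydrodynamic fields. The expected picture of heat transport, diffusive for pinned lattices and anomalous for unpinned chains, rests on the assumption that only the obvious quantities are conserved \cite{BLR,Spohn14}. To justify this assumption it is not enough to study densities of finite range. Quasi-local quantities, whose densities have decaying tails, obstruct relaxation just as well, and they may exist in addition to the local ones \cite{IMPZ}. Pinned lattices even come with a natural candidate. Their phonon number is conserved by all collisions of low order \cite{Lukkarinen,HL}, and one may ask whether it can be completed to an exact conservation law.

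In this paper we determine the analytic quasi-local conserved quantities of the lattices
\begin{equation}\label{eqn:standard}
H=\sum_{x\in\Z^d}\Big(\tfrac12 p_x^2+U(q_x)+\sum_{i=1}^d V(q_{x+e_i}-q_x)\Big)\quad,
\end{equation}
where $d\geq1$ and $U,V$ are real-analytic with $U'(0)=0$, $U''(0)\geq0$ and $V''(0)>0$. Our classification theorem (Theorem \ref{theo:classification}) states that every such quantity is a multiple of the energy if $U\neq 0$, and a combination of energy and momentum if $U=0$. The only exceptions are the harmonic lattices and the unpinned Toda chain in $d=1$. We assume neither weak anharmonicity nor a rate of decay for the tails beyond summability. The theorem covers the harmonically pinned Toda chain (Example \ref{ex:pinnedToda}), for which simulations led Lebowitz and Scaramazza to ask about hidden conservation laws \cite{LS}, see also \cite{DKLS}.

The classification follows from a general non-existence theorem (Theorem \ref{theo:criterion}) for crystals with any unit cell and any finite-range interaction, under the hypothesis that the Bloch variety is irreducible. It shows that a single non-zero tree-level scattering amplitude rules out all conserved quantities without linear term, except for the energy. These quantities may even be formal power series, provided that each Taylor coefficient is square-summable. As a consequence, the absence of further conservation laws is generic in a strong sense: along suitable lines of interactions it fails for at most one value of the coupling (Corollary \ref{cor:generic}).

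The proof treats the amplitudes as obstructions to extending a conserved quantity of the harmonic crystal to the anharmonic one. No bounded number of these obstructions suffices for all crystals, because the phonon number survives to an order which grows with the pinning (Remark \ref{rem:number}). We therefore use infinitely many of them. Complex wave numbers turn one non-zero amplitude into non-zero amplitudes with arbitrarily many legs. An irreducibility argument carries these back to real collisions, including those which change the phonon number. An averaging argument then shows that only the energy is conserved in all of these collisions.

Our results concern quantities which have a Taylor expansion at the equilibrium configuration. They do not exclude conserved quantities which are merely measurable with respect to a Gibbs state, so they do not establish the ergodic hypothesis.

The paper is organized as follows. Section \ref{sec:notation} fixes the classes of extensive quantities. Section \ref{sec:crystals} introduces crystals, their resonances and their amplitudes. Section \ref{sec:obstructions} proves the non-existence theorem, and Section \ref{sec:lattices} applies it to the lattices \eqref{eqn:standard}.

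\paragraph{Comparison to earlier work:}
Chains with higher \emph{local} conservation laws have been classified by the symmetry approach, see Yamilov \cite{Yamilov}. For quantum spin systems, the absence of local conserved quantities has been proved in many models following Shiraishi \cite{Shiraishi}, see e.g.\ \cite{Hokkyo}. These methods start from the term of largest range in a density, and a quasi-local density has no such term. For spin systems the quasi-local problem is stated as open in \cite{Typicality}. Related results in other settings are those of Gurevich and Suhov on classical gases \cite{GS} and of Singh, Dhar and Moudgalya on confined hard rods \cite{SDM}. To our knowledge, the absence of quasi-local conservation laws was not known for pinned lattices or for anharmonic crystals in dimension $d\geq2$.

Several of our ingredients have precedents. Proposition \ref{propo:obstruction} is the argument of Poincar\'e in the form given by Zakharov and Schulman \cite{ZS}, which we adapt to square-integrable symbols. Their method leaves one with a functional equation on the resonances. For four-phonon collisions this equation was studied by Spohn \cite{Spohn06} and by Lukkarinen and Spohn \cite{LuSp}, and there it has the phonon number as an extra solution. Proposition \ref{propo:gluing} uses the familiar factorization of tree amplitudes at their poles, and is in the spirit of the theorem of Aks that scattering implies production \cite{Aks}. Lemma \ref{lem:irreducible} is close to Serre's theory of maximal morphisms \cite{Serre}. Comparing a chain with its tangent Toda chain, as we do in Proposition \ref{propo:seed}, is a standard device, see e.g.\ \cite{BCP}.

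\section{Notation and conventions}\label{sec:notation}
We write $[n]=\{1,\dots,n\}$, and $\pi\vdash S$ means that $\pi$ is a partition of the set $S$. The dot product on $\C^\nu$ is bilinear. Wave numbers $k\in\T^d=(\R/2\pi\Z)^d$ are identified with the points $z=e^{\ii k}$ of $(\C^\times)^d$. Pairs $\kappa=(z,\omega)$ of a complex wave number and a frequency form the group
\begin{equation}
\G:=(\C^\times)^d\times\C\quad,
\end{equation}
which we write additively. For a tuple $(\kappa_1,\dots,\kappa_n)$ and $S\subseteq[n]$ we set $\kappa_S=(z_S,\omega_S):=\sum_{j\in S}\kappa_j$. The entries of a tuple are called its legs. Null sets in a real manifold refer to the Lebesgue measure class.

A configuration is a family $w=(w_x)_{x\in\Z^d}$ with $w_x=(q_x,p_x)\in\R^\nu\times\R^\nu$. An \emph{extensive quantity} is a formal series
\begin{equation}
Q=\sum_{n\geq1}\frac1{n!}\,Q_n(w,\dots,w)
\end{equation}
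of symmetric, translation invariant multilinear forms on finitely supported configurations. We call it \emph{square-summable} if the tensor-valued kernel of each $Q_n$ satisfies
\[
\sum_{x_2,\dots,x_n}|Q_n(0,x_2,\dots,x_n)|^2<\infty\quad.
\]
No uniformity in $n$ is required. The \emph{symbol}
\begin{equation}
\widehat Q_n(k_1,\dots,k_n):=\sum_{x_2,\dots,x_n}Q_n(0,x_2,\dots,x_n)\,e^{\ii\sum_{j\geq2}k_j\cdot x_j}
\end{equation}
is then an $L^2$ function on the torus $\Gamma_n:=\{k\in(\T^d)^n:\sum_jk_j=0\}$. We regard it as a symmetric multilinear form on plane waves $x\mapsto\xi z^x$ of total wave number zero, and we usually suppress the wave numbers.

\begin{defi}\label{def:quasilocal}
An \emph{analytic quasi-local quantity} is a sum $Q=\sum_\Lambda\Phi_\Lambda$ over the finite subsets $\Lambda\subset\Z^d$, where the $\Phi_\Lambda$ form a translation covariant family of functions of $(w_x)_{x\in\Lambda}$ with $\Phi_\Lambda(0)=0$. We require that for each $R>0$ there is $\delta>0$ such that every $\Phi_\Lambda$ extends holomorphically to the set where all coordinates lie within distance $\delta$ of $[-R,R]$, and
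\[
\sum_{\Lambda\ni0}\sup|\Phi_\Lambda|<\infty\quad,
\]
with the suprema taken over this set.
\end{defi}

Such a sum converges on finitely supported configurations and is real-analytic on each finite-dimensional space of them. Hence it is determined there by its Taylor series, which is an extensive quantity. By the Cauchy estimates, each $\Lambda\ni0$ contributes to $\widehat Q_n$ a trigonometric polynomial bounded by $C_n\sup|\Phi_\Lambda|$. The symbols are therefore continuous, and the Taylor series is square-summable.

\section{Crystals and their scattering amplitudes}\label{sec:crystals}
A \emph{crystal} is a Hamiltonian
\begin{equation}
H=\sum_{x\in\Z^d}\Big(\tfrac12|p_x|^2+W(\tau_xq)\Big)\quad,
\end{equation}
where $\tau_x$ is the translation and $W$ is a real-analytic function of finitely many $q_y$. We assume that $W(0)=0$ and that $q=0$ is an equilibrium. Masses have been absorbed by rescaling. The symbols $\widehat W_m$ of the total potential energy are Laurent polynomials in the $z_j$. The dynamical matrix $D(z)$ is defined by $\widehat W_2(\xi'z^{-x},\xi z^x)=\xi'\cdot D(z)\xi$, so that $D(z^{-1})=D(z)^{\mathrm T}$.

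The Taylor coefficients of the Hamiltonian vector field $X=\sum_m\frac1{m!}X_m$ act on plane waves by
\begin{equation}
X_1(q,p)=\big(p,-D(z)q\big)\quad,\qquad
X_m(w_1,\dots,w_m)=\big(0,-\widehat W_{m+1}(\,\cdot\,,q_1,\dots,q_m)\big)\quad(m\geq2)\quad.
\end{equation}
The wave number of the output is the sum of those of the inputs.

A quantity $Q$ is \emph{conserved} if its derivative along $X$ vanishes on finitely supported configurations, order by order in the formal case. For square-summable $Q$, the Fourier transform of this condition reads
\begin{equation}\label{eqn:conserved}
\sum_{\varnothing\neq S\subseteq[n]}\widehat Q_{n-|S|+1}\Big(X_{|S|}\big((w_j)_{j\in S}\big),(w_j)_{j\notin S}\Big)=0\qquad\text{a.e.\ on }\Gamma_n\quad,
\end{equation}
for all $n\geq1$. For $n=1$ it says that
\begin{equation}\label{eqn:linear}
Q_1=\sum_x b\cdot p_x\qquad\text{with}\qquad D(1)\,b=0\quad.
\end{equation}

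\begin{defi}
A crystal is \emph{admissible} if $D(z)$ is positive semi-definite for $z\in\T^d$ and the polynomial $\Delta(z,\omega):=\det(\omega^2-D(z))$ is irreducible in $\C[z^{\pm1},\omega]$. Its zero set $\B\subset\G$ is the \emph{Bloch variety}.
\end{defi}

\begin{ex}\label{ex:standard}
For the lattice \eqref{eqn:standard} we normalize $U(0)=V(0)=0$ and, by rescaling time, $V''(0)=1$. We write $\mu:=U''(0)$, $u_m:=U^{(m)}(0)$ and $v_m:=V^{(m)}(0)$. Denoting the components of $z$ by $z^{(i)}$, we have
\begin{equation}\label{eqn:vertices}
D(z)=\mu+\sum_{i=1}^d\Big(2-z^{(i)}-\frac{1}{z^{(i)}}\Big)\quad,\qquad
\widehat W_m=u_m+v_m\sum_{i=1}^d\prod_{j=1}^m\big(z_j^{(i)}-1\big)\quad.
\end{equation}
Since $D$ has a simple pole along $z^{(1)}=0$, it is not a square. Hence the lattice is admissible.
\end{ex}

\begin{ex}\label{ex:Toda}
Let $d=1$, $U=0$ and $V'(r)=V'(0)+F(r)$ with $F(r)=(e^{\lambda r}-1)/\lambda$. This is the Toda chain, and for $\lambda=0$ the harmonic chain. Setting $F_x:=F(q_{x+1}-q_x)$, the equations of motion give $\dot p_x=F_x-F_{x-1}$ and $\dot F_x=(\lambda F_x+1)(p_{x+1}-p_x)$. It follows that
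\begin{equation}\label{eqn:Todacharge}
\sum_x\Big(\tfrac\lambda3\,p_x^3+(p_x+p_{x+1})F_x\Big)
\end{equation}
is conserved \cite{Henon}. It has no linear term and is not a multiple of $H$. Similarly, every harmonic lattice \eqref{eqn:standard} conserves $\sum_x(p_xq_{x+e_1}-p_{x+e_1}q_x)$.
\end{ex}

From now on all crystals are admissible. The Bloch variety is invariant under $\kappa\mapsto-\kappa$ and under $\omega\mapsto-\omega$. Let $\B^\circ\subset\B$ be the smooth, irreducible open subset where $\omega\neq0$ and $\omega^2$ is a simple eigenvalue of $D(z)$. On $\B^\circ$ the frequency is locally a holomorphic function of $k$, and we denote the group velocity by $v(\kappa):=\partial\omega/\partial k\in\C^d$.

The real locus $\B_\R:=\{\kappa\in\B^\circ:z\in\T^d\}$ has real frequencies. It has $2\nu$ points over almost every $k\in\T^d$, and we equip it with the measure $\mathrm dk$. Each of its non-empty open subsets is Zariski dense in $\B$.

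\begin{lem}\label{lem:velocity}
\begin{itemize}
\item[(a)] The velocity is not constant on any non-empty open subset of $\B^\circ$ or of $\B_\R$.
\item[(b)] If $v(\kappa)\neq v(\kappa')$, then the tangent spaces $T_\kappa\B$ and $T_{\kappa'}\B$ span the Lie algebra of $\G$.
\item[(c)] If $g\in\G$ satisfies $\B+g=\B$, then its frequency is zero.
\end{itemize}
\end{lem}
\begin{proof}
For (a), a locally constant velocity would be constant by irreducibility. It would then vanish, because it is odd under $\omega\mapsto-\omega$. So $\omega$ would be constant and odd, hence zero, which is impossible. For (b), the tangent space at $\kappa$ is the hyperplane $\delta\omega=v(\kappa)\cdot\delta k$. For (c), use that the roots $\omega$ of $\Delta(z,\omega)$ sum to zero for every $z$.
\end{proof}

We will often use (b) in the following form. In a tuple with pairwise distinct velocities, any variation of some of the legs can be \emph{compensated} by two other legs, so that the total stays fixed. The same holds for real tuples and real variations.

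\begin{defi}
An \emph{$n$-resonance}, for $n\geq4$, is a tuple in $(\B^\circ)^n$ with $\kappa_{[n]}=0$. It is \emph{regular} if its velocities are pairwise distinct and $\kappa_S\notin\B$ whenever $2\leq|S|\leq n-2$. It is \emph{real} if all legs lie in $\B_\R$.
\end{defi}

Near a regular resonance, the resonances form a manifold, and forgetting two or more legs is a submersion.

\begin{lem}\label{lem:exist}
Regular $n$-resonances exist for every $n\geq5$.
\end{lem}
\begin{proof}
Let $N=\{3,\dots,n\}$. By Lemma \ref{lem:velocity}, a generic tuple $(\kappa_j)_{j\in N}$ has distinct velocities, satisfies $\kappa_S\notin\B$ for all $S\subseteq N$ with $|S|\geq2$, and extends to a resonance with $v(\kappa_1)\neq v(\kappa_2)$. We keep $\kappa_1$ and $\kappa_2$ fixed and move the other legs in a small connected manifold on which $\kappa_N$ is constant. Since $|N|\geq3$, each $\kappa_j$ with $j\in N$ sweeps out an open subset of $\B^\circ$. So its velocity generically differs from $v(\kappa_1)$ and $v(\kappa_2)$.

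Up to complements, it remains to consider $S=\{1\}\cup S'$ with $\varnothing\neq S'\subsetneq N$. If $|S'|=1$ and $\kappa_S\in\B$ identically, then $\B+\kappa_1=\B$, contradicting Lemma \ref{lem:velocity} (c). The case $|N\setminus S'|=1$ follows by passing to the complement. In all other cases $\kappa_{S'}$ is a submersion to $\G$. Hence a generic point of our manifold is regular.
\end{proof}

We now define the amplitudes. For $\kappa\in\B^\circ$, let $e(\kappa)$ be an eigenvector of $D(z)$ with eigenvalue $\omega^2$, chosen locally holomorphically, and set $w(\kappa):=(e(\kappa),-\ii\omega\,e(\kappa))$. The number $c(\kappa):=e(\kappa)\cdot e(-\kappa)$ is non-zero since the eigenvalue is simple. The associated spectral projector is
\begin{equation}\label{eqn:projector}
\xi\longmapsto c(\kappa)^{-1}\,\big(e(-\kappa)\cdot\xi\big)\,e(\kappa)\quad.
\end{equation}
Given a tuple in $(\B^\circ)^n$, we put $q_{\{j\}}:=e(\kappa_j)$ and define recursively, for $|S|\geq2$,
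\begin{equation}\label{eqn:recursion}
J_S:=\sum_{\pi\vdash S,\ |\pi|\geq2}\widehat W_{|\pi|+1}\big(\,\cdot\,,(q_B)_{B\in\pi}\big)\quad,\qquad
q_S:=\big(\omega_S^2-D(z_S)\big)^{-1}J_S\quad,
\end{equation}
as long as the inverses exist. The plane waves $w_S:=(q_S,-\ii\omega_Sq_S)$, of wave number $z_S$, then satisfy
\begin{equation}\label{eqn:perturbiner}
-\ii\omega_S\,w_S=\sum_{\pi\vdash S}X_{|\pi|}\big((w_B)_{B\in\pi}\big)\quad.
\end{equation}

\begin{defi}
The \emph{amplitude} of a regular $n$-resonance is $A_n:=e(\kappa_n)\cdot J_{[n-1]}$. The crystal \emph{scatters} if $A_n\neq0$ at some regular $n$-resonance, real or not, for some $n\geq4$.
\end{defi}

Unfolding \eqref{eqn:recursion} writes $A_n$ as a sum over the trees with $n$ labeled leaves and internal vertices of valence at least three. The leaves carry $e(\kappa_j)$, the vertices carry $\widehat W_m$, and an internal edge which cuts off the legs in $S$ carries $(\omega_S^2-D(z_S))^{-1}$. Reversing an edge transposes this matrix, so the sum does not depend on the choice of root. Thus $A_n=e(\kappa_j)\cdot J_{[n]\setminus j}$ for every $j$. The regular resonances with $A_n\neq0$ form a Zariski open subset of the variety of resonances, which does not depend on the normalization of the eigenvectors.

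\begin{rem}
The recursion \eqref{eqn:recursion} is the perturbiner expansion of \cite{RS}. It is the tree formula for the homotopy transfer of the interaction to the solutions of the linearized equation, see \cite{MSW}. We use it only through \eqref{eqn:perturbiner}.
\end{rem}

\section{Obstructions to the existence of conservation laws}\label{sec:obstructions}
Throughout this section, $Q$ is a square-summable conserved quantity with $Q_1=0$. Its quadratic part assigns to each phonon the charge
\begin{equation}\label{eqn:f}
f(\kappa):=\frac{\widehat Q_2\big(w(\kappa),w(-\kappa)\big)}{2\,\omega\,c(\kappa)}\quad,\qquad\kappa\in\B_\R\quad.
\end{equation}
We fix a finite Borel representative of this function. For $Q=H$ one finds $f=\omega$. Our goal is to show that $f$ is a multiple of $\omega$ whenever the crystal scatters. The first step identifies the obstruction.

\begin{propo}\label{propo:obstruction}
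Near a real regular $n$-resonance with $A_n\neq0$, we have $\sum_{j=1}^nf(\kappa_j)=0$ almost everywhere on the manifold of real resonances.
\end{propo}
\begin{proof}
Let $Y$ be a small neighborhood of the given point in the set of real tuples with total wave number zero. The wave numbers identify $Y$ with an open subset of $\Gamma_n$. The resonances in $Y$ are the zeros of $E:=\omega_{[n]}$. The waves $w_B$ with $|B|\leq n-2$ are smooth on $Y$, and those with $|B|=n-1$ are defined where $E\neq0$. Set
\begin{equation}
\Theta:=\sum_{\pi\vdash[n],\ |\pi|\geq2}\widehat Q_{|\pi|}\big((w_B)_{B\in\pi}\big)\quad.
\end{equation}
We apply \eqref{eqn:conserved} to the waves $(w_B)_{B\in\pi}$ and sum over all $\pi$ with $|\pi|\geq2$. This is legitimate because the maps $\Gamma_n\to\Gamma_{|\pi|}$ preserve Haar measure. Using $Q_1=0$ and \eqref{eqn:perturbiner}, we obtain $-\ii E\,\Theta=0$. Hence $\Theta=0$ almost everywhere.

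All terms of $\Theta$ lie in $L^2(Y)$, except possibly those for the partitions $\{\{j\},[n]\setminus j\}$. So the sum of these $n$ terms is square-integrable too. For $B=[n]\setminus j$ we have $z_B=z_j^{-1}$ and $\omega_B^2-\omega_j^2=E(E-2\omega_j)$. By \eqref{eqn:projector}, the product $E\,w_B$ extends smoothly to $Y$, and
\begin{equation}
E\,w_B\big|_{E=0}=-\frac{A_n}{2\,\omega_j\,c(\kappa_j)}\,w(-\kappa_j)\quad.
\end{equation}
Therefore the function $\Psi:=\sum_j\widehat Q_2\big(w(\kappa_j),E\,w_{[n]\setminus j}\big)$ satisfies $\Psi/E\in L^2(Y)$, and its expression at $E=0$ is $-A_n\sum_jf(\kappa_j)$.

It remains to justify restricting to $E=0$. The function $\Psi$ is a finite sum of products of a smooth function and an $L^2$ function of a single wave number $k_j$. The map $(k_j,E):Y\to\T^d\times\R$ is a submersion, since two other legs have distinct velocities. Hence, for $\chi\in C_c^\infty(Y)$, the integral
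\[
I(s):=\int_Y\chi\,\Psi\,\delta(E-s)
\]
is continuous in $s$. As $I(s)/s$ is integrable, $I(0)=0$. This holds for every $\chi$, which proves the claim.
\end{proof}

The second step shows that one non-zero amplitude produces infinitely many. Here it is essential to allow complex wave numbers.

\begin{propo}\label{propo:gluing}
Let $a,b\geq4$. If $A_a$ and $A_b$ are each non-zero at some regular resonance, then so is $A_{a+b-2}$. In particular, a crystal which scatters has non-zero amplitudes for infinitely many $n$.
\end{propo}
\begin{proof}
Write $n=a+b-2$ and $[n]=L\sqcup R$ with $|L|=a-1$ and $|R|=b-1$. For each of the two amplitudes, consider the possible last legs of regular resonances at which it is non-zero. They form a constructible subset of $\B^\circ$ with non-empty interior, hence contain a dense Zariski open set. So we can find $\kappa\in\B^\circ$ and regular resonances $\big((\kappa_i)_{i\in L},-\kappa\big)$ and $\big((\kappa_j)_{j\in R},\kappa\big)$ with $A_a\neq0$ and $A_b\neq0$. Let $F_L$ and $F_R$ be small connected manifolds of such resonances with $\kappa$ fixed. Every point of $F_L\times F_R$ defines an $n$-resonance.

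We claim that a generic point of $F_L\times F_R$ satisfies all regularity conditions except for $\kappa_L=-\kappa_R\in\B$. Since $|L|,|R|\geq3$, each leg is a submersion to $\B^\circ$. So all velocities are distinct on a dense open set, to which we restrict.

Let $S\neq L,R$ with $2\leq|S|\leq n-2$. If $S$ or its complement lies in $L$ or in $R$, then $\kappa_S\notin\B$ by regularity of the two given resonances. Otherwise $S\cap L$ and $S\cap R$ are non-empty proper subsets of $L$ and $R$. In this case the image of the differential of $\kappa_{S\cap L}$ on $F_L$ contains $T_{\kappa_i}\B$ for some $i\in L$. Indeed, if $|L\setminus S|\geq2$, we vary one leg of $S\cap L$ and compensate in $L\setminus S$. If $L\setminus S=\{i\}$, then $\kappa_{S\cap L}=\kappa-\kappa_i$. The same holds on $F_R$. By Lemma \ref{lem:velocity} (b), $\kappa_S$ is a submersion to $\G$, so it generically avoids $\B$. This proves the claim.

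Near such a generic point, the $n$-resonances form a manifold on which $\kappa_L$ is a submersion to $\G$. Let $\ell(z)$ be the simple eigenvalue of $D(z)$ determined by $\kappa$, and put $\rho:=\omega_L^2-\ell(z_L)$. The resonances with $\rho\neq0$ are dense and regular. The trees containing the edge between $L$ and $R$ sum to $J_R\cdot(\omega_L^2-D(z_L))^{-1}J_L$, and all other trees are holomorphic. By \eqref{eqn:projector}, $\rho A_n$ extends holomorphically, with the value $A_aA_b/c(\kappa)\neq0$ at our point. Hence $A_n\neq0$ at nearby regular resonances.
\end{proof}

The resonances constructed in this way may be far from the real ones. In order to return to real resonances, we determine the irreducible components of the fibers of the sum maps.

\begin{lem}\label{lem:irreducible}
There exist an isogeny $\varpi:\G'\to\G$, with $\G'\cong(\C^\times)^d\times\C$, and a lift $\iota:\B^\circ\to\G'$ of the inclusion such that the general fiber of
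\[
(\B^\circ)^4\longrightarrow\G'~,\quad(\kappa_1,\dots,\kappa_4)\longmapsto\sum_{j=1}^4\iota(\kappa_j)
\]
is irreducible.
\end{lem}
\begin{proof}
For $r\geq2$ the sum map $(\B^\circ)^r\to\G$ is dominant. Let $Y_r$ be the normalization of $\G$ in the algebraic closure of $\C(\G)$ inside the function field of $(\B^\circ)^r$. Then $Y_r\to\G$ is finite, and the sum map factors through a morphism $(\B^\circ)^r\to Y_r$ with irreducible general fiber. We will show that $Y_4\to\G$ is unramified.

The morphism $(\B^\circ)^4\to Y_2\times Y_2$ has irreducible general fiber, and its target is normal. So every regular function on $Y_4$, being integral over $\G$, descends to $Y_2\times Y_2$. This gives a morphism $Y_2\times Y_2\to Y_4$ which covers the addition of $\G$. Together with the first projection it defines a morphism $Y_2\times Y_2\to Y_4\times\G$. Both sides are irreducible and finite over $\G\times\G$, so this morphism is surjective.

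Given $y\in Y_4$ over $g\in\G$, choose $g_1$ such that $g_1$ and $g-g_1$ lie outside the branch locus of $Y_2$. Choose a preimage $(y_1,y_2)$ of $(y,g_1)$. Varying $y_2$ yields a local holomorphic section of $Y_4\to\G$ through $y$. Since $Y_4$ is normal, it is locally irreducible, so this section is a local isomorphism.

Thus $Y_4\to\G$ is a connected finite \'etale cover, that is, an isogeny $\varpi$. Fixing three of the four legs shows that the inclusion of $\B^\circ$ has a lift $\iota$. Finally, $\sum_j\iota(\kappa_j)$ and the morphism $(\B^\circ)^4\to Y_4$ lift the same map, so they differ by an element of $\ker\varpi$.
\end{proof}

The map $\iota$ sends $\B_\R$ to the connected group $\G'_\R:=\varpi^{-1}(\T^d\times\R)\cong\T^d\times\R$. We can now solve the functional equation for $f$.

\begin{propo}\label{propo:invariants}
If the crystal scatters, then $f=\alpha\,\omega$ almost everywhere, for some constant $\alpha$.
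\end{propo}
\begin{proof}
By Proposition \ref{propo:gluing}, there is an infinite set $\mathcal N$ of integers $n\geq6$ for which $A_n\neq0$ at some regular resonance. For each $n\in\mathcal N$ we pick such a resonance and put $c_n:=\sum_j\iota(\kappa_j)\in\ker\varpi$.

We first show that
\begin{equation}\label{eqn:ae}
\sum_{j=1}^nf(\kappa_j)=0\qquad\text{a.e.\ on}\quad M_n:=\Big\{\kappa\in\B_\R^n:\sum_j\iota(\kappa_j)=c_n,\ v(\kappa_1)\neq v(\kappa_2)\Big\}\quad.
\end{equation}
Let $Z_n$ be the variety of complex tuples with $\sum_j\iota(\kappa_j)=c_n$. Let $Z_n^*$ be its non-empty Zariski open subset of regular resonances with $A_n\neq0$. Forgetting the first four legs is a submersion on $Z_n^*$. Together with Lemma \ref{lem:irreducible}, this shows that the fiber of $Z_n$ over a general $(\kappa_5,\dots,\kappa_n)$ is irreducible and meets $Z_n^*$. Almost every real $(\kappa_5,\dots,\kappa_n)$ is general in this sense.

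The corresponding fiber of $M_n$ is locally a real form of the smooth part of this complex fiber, so almost all of its points lie in $Z_n^*$. Since $M_n\to\B_\R^{n-4}$ is a submersion, almost all points of $M_n$ lie in $Z_n^*$. Now \eqref{eqn:ae} follows from Proposition \ref{propo:obstruction}.

Next we derive a bound which is independent of $n$. Choose $C$ such that the set
\[
\mathcal A:=\{\kappa\in\B_\R:|f(\kappa)|\leq C,\ |f(-\kappa)|\leq C\}
\]
has positive measure. For $r\geq2$, the map $\sum_j\iota(\kappa_j)$ is a submersion almost everywhere on $\B_\R^r$. So it pushes the measure on $\mathcal A^r$ forward to a measure with an integrable density $h_r$ on $\G'_\R$, and $h_{r+s}=h_r*h_s$.

There is $c_0\in\ker\varpi$ with $\iota(-\kappa)=c_0-\iota(\kappa)$. Hence $h_2(g)=h_2(2c_0-g)$, and
\begin{equation}
h_4(2c_0+g)=\int h_2(g')\,h_2(g'-g)\,\mathrm dg'
\end{equation}
is positive for $g$ in a neighborhood of zero. Let $\omega_{\max}$ be the supremum of $|\omega|$ on $\B_\R$. The set $K\subset\G'_\R$ of points with $|\omega|\leq2\omega_{\max}$ is compact and invariant under $\ker\varpi$. Since $\G'_\R$ is connected, $h_r$ is positive on $K$ for some large multiple $r$ of $4$. We fix this $r$.

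Let $n\in\mathcal N$ with $n\geq r+2$. For almost every $(\kappa_{r+1},\dots,\kappa_n)\in\B_\R^{n-r}$ with $|\sum_{j>r}\omega_j|\leq2\omega_{\max}$, the fiber of $M_n$ over this point meets $\mathcal A^r$ in a set of positive measure. By \eqref{eqn:ae} and Fubini's theorem, we obtain for almost every such point
\begin{equation}\label{eqn:bound}
\Big|\sum_{j>r}f(\kappa_j)\Big|\leq rC\quad.
\end{equation}

Almost every point of $\B_\R$ is a point of approximate continuity of $f$. Take two such points $\kappa_\pm$ with $\omega_+>0>\omega_-$. We can write $n-r=N_++N_-$ with $N_\pm\geq0$ and $|N_+\omega_++N_-\omega_-|\leq\omega_{\max}$. Applying \eqref{eqn:bound} with $N_\pm$ legs close to $\kappa_\pm$ gives
\[
|N_+f(\kappa_+)+N_-f(\kappa_-)|\leq rC\quad.
\]
Dividing by $n$ and letting $n\to\infty$ in $\mathcal N$, we find $f(\kappa_+)/\omega_+=f(\kappa_-)/\omega_-$. This holds for all such pairs, so $f/\omega$ is constant almost everywhere.
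\end{proof}

We arrive at the main result of this section.

\begin{theo}\label{theo:criterion}
Suppose that an admissible crystal scatters. Then every square-summable conserved quantity without linear term is a multiple of $H$. Consequently, the square-summable conserved quantities form a space of dimension at most $1+\dim\ker D(1)$.
\end{theo}
\begin{proof}
By Proposition \ref{propo:invariants}, we may subtract a multiple of $H$ and assume that $f=0$. Suppose that $Q_m=0$ for all $m<n$, where $n\geq2$. Then \eqref{eqn:conserved} reduces to
\begin{equation}
\omega_{[n]}\ \widehat Q_n\big(w(\kappa_1),\dots,w(\kappa_n)\big)=0\quad,
\end{equation}
for almost all real tuples of total wave number zero.

For $n=2$, the factor $\omega_{[2]}$ vanishes only if $\kappa_2=-\kappa_1$. In that case the second factor vanishes, since $f=0$. For $n\geq3$, we have $v(\kappa_1)\neq v(\kappa_2)$ almost everywhere by Lemma \ref{lem:velocity} (a). There $\omega_{[n]}$ is a submersion, so its zero set is null. The vectors $w(\kappa)$ over almost any wave number form a basis of $\C^{2\nu}$, so $Q_n=0$ in both cases. By induction $Q=0$. The bound on the dimension follows from \eqref{eqn:linear}.
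\end{proof}

In particular, a crystal which scatters and has $D(1)$ invertible conserves only its energy. If instead $\ker D(1)$ consists of rigid translations which preserve the potential, then it conserves only its energy and the corresponding momenta. The hypothesis of scattering holds generically in the following sense.

\begin{cor}\label{cor:generic}
Let $H$ be admissible, let $n\geq5$, and let $\varphi\neq0$ be a real linear form in finitely many $q_y$. Then the conclusion of Theorem \ref{theo:criterion} holds for the crystal
\[
H+\frac t{n!}\sum_x\varphi(\tau_xq)^n
\]
for all $t\in\R$, with at most one exception.
\end{cor}
\begin{proof}
The new term does not change $\B$. It adds $t\prod_j\varphi\big(e(\kappa_j)z_j^x\big)$ to $A_n$. The eigenvectors over a general $z$ span $\C^\nu$, so $\varphi\big(e(\kappa)z^x\big)$ is non-zero on a dense open subset of $\B^\circ$. By Lemma \ref{lem:exist} and a small variation of the legs, there is a regular resonance at which the product is non-zero. There $A_n$ vanishes for at most one $t$.
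\end{proof}

\section{Conservation laws of nearest-neighbor lattices}\label{sec:lattices}
In this section we determine which of the lattices \eqref{eqn:standard} scatter. We use the notation of Example \ref{ex:standard} and normalize $e(\kappa)=1$. The main computation concerns the four-point amplitude of a chain. For $d=1$ we abbreviate $\Pi:=\prod_{j=1}^n(z_j-1)$, so that $\widehat W_n=u_n+v_n\Pi$.

\begin{lem}\label{lem:four}
Let $d=1$. If $A_4$ vanishes at all regular $4$-resonances, then
\begin{equation}\label{eqn:fourconditions}
u_3=u_4=0\quad,\qquad v_4=v_3^2\quad,\qquad\mu\,v_3=0\quad.
\end{equation}
\end{lem}
\begin{proof}
Our strategy is to parametrize the resonances by a cubic surface on which the amplitude is explicit. Put $M=\mu+2$, so that $\B$ is the curve $\omega^2=M-z-z^{-1}$. For generic parameters $s,t$ we set $a=s+s^{-1}$, $b=s-s^{-1}$ and $T_1=t^2$. Let $Y\neq Y'$ be the roots of
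\begin{equation}\label{eqn:quadratic}
Y^2+2aT_1Y+b^2T_1^2-4MT_1-4=0\quad.
\end{equation}
Write $Y=y+y^{-1}$ and $\eta=y-y^{-1}$, and similarly for $Y'$. We define
\begin{equation}
\kappa_{1,2}:=\Big(sy^{\pm1},\tfrac12\big(bt\mp\eta/t\big)\Big)\quad,\qquad
\kappa_{3,4}:=-\Big(sy'^{\,\pm1},\tfrac12\big(bt\mp\eta'/t\big)\Big)\quad.
\end{equation}
These points sum to zero. They lie on $\B$, because $\omega_1^2-\omega_2^2=-b\eta=D(z_1)-D(z_2)$, while $\omega_1^2+\omega_2^2=D(z_1)+D(z_2)$ is equivalent to \eqref{eqn:quadratic}. The three channels $(Z_i,E_i):=\kappa_1+\kappa_{i+1}$ are
\begin{equation}
(s^2,\,bt)\quad,\qquad\Big(y/y',\,-\frac{\eta-\eta'}{2t}\Big)\quad,\qquad\Big(yy',\,-\frac{\eta+\eta'}{2t}\Big)\quad.
\end{equation}

We check that a generic member of this two-parameter family is regular. The curve $\B$ is not invariant under any non-zero translation, so the addition $\B\times\B\to\G$ has finite fibers away from $0$. Since $Z_i\neq1$, each channel is therefore a finite-to-one function of $(s,t)$. So it generically avoids any given algebraic curve in the surface $\G$. A failure of regularity forces some channel to lie on $\B$, or to be a sum of two points of $\B$ with equal velocities or with a vanishing frequency. These conditions confine the channel to an algebraic curve. For the same reason, $\beta_i:=Z_i-2+Z_i^{-1}$ is generically non-zero.

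Put $T_i:=E_i^2/\beta_i$, which agrees with the previous definition for $i=1$. We have $(\eta-\eta')^2=\beta_2(\beta_3+4)$ and $(\eta+\eta')^2=\beta_3(\beta_2+4)$. Moreover, $(\beta_2+4)(\beta_3+4)=(Y+Y')^2$ and $\beta_2+\beta_3+4=YY'$. Inserting the sum and the product of the roots of \eqref{eqn:quadratic}, we find
\begin{equation}
\beta_i+4=4T_jT_l\quad,\qquad T_1T_2T_3-T_1-T_2-T_3=M\quad,
\end{equation}
for $\{i,j,l\}=\{1,2,3\}$. Let $x_i:=1+T_i$, and let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the $x_i$. The last equation becomes
\begin{equation}\label{eqn:surface}
\sigma_3-\sigma_2=\mu\quad.
\end{equation}
This surface is irreducible. Our family is Zariski dense in it, because $T_1=t^2$ and $4T_2T_3=a^2$ are independent. Using $\Pi=(a-Y)(a-Y')$, we further compute
\begin{equation}
\Delta_i:=\Delta(Z_i,E_i)=\beta_ix_i-\mu=4x_jx_l+3\mu\quad,\qquad\Pi=4(\sigma_3+\mu)\quad.
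\end{equation}

The amplitude consists of the quartic vertex and of one term for each channel. The latter is $\Delta_i^{-1}(u_3+v_3P_i)(u_3+v_3P_i')$, where $P_i$ and $P_i'$ are the products in \eqref{eqn:vertices} for the two cubic vertices. They satisfy $P_iP_i'=-\beta_i\Pi$. The reflection $z_j\mapsto z_j^{-1}$, with frequencies fixed, preserves regularity and $\Pi$, and it changes the signs of $P_i$ and $P_i'$. Averaging $A_4=0$ over this reflection shows that
\begin{equation}\label{eqn:even}
u_4+v_4\Pi+\sum_{i=1}^3\frac{u_3^2-v_3^2\,\Pi\,(\Delta_i+\mu)/x_i}{\Delta_i}=0
\end{equation}
identically on the surface \eqref{eqn:surface}.

Suppose that $\mu>0$. The surface contains the curve $x_2x_3=-3\mu/4$, $x_1=-\mu/(3\mu+4x_2+4x_3)$. On this curve $\Delta_1=0$, while $x_1$, $\Delta_2$ and $\Delta_3$ are non-constant, and $\Pi=\mu(4-3x_1)$. Multiplying \eqref{eqn:even} by $\Delta_1$ and restricting to the curve gives
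\[
u_3^2=v_3^2\,\mu^2\,(4/x_1-3)\quad.
\]
Hence $u_3=v_3=0$. Since $\Pi$ is non-constant, \eqref{eqn:even} then gives $u_4=v_4=0$.

Suppose that $\mu=0$. Then $\sum_ix_i^{-1}=1$, and \eqref{eqn:even} reads
\[
u_4+4(v_4-v_3^2)\,\sigma_3+u_3^2\,\frac{\sigma_1}{4\sigma_3}=0\quad.
\]
As $\sigma_1$ and $\sigma_3$ are independent on the surface, \eqref{eqn:fourconditions} follows.
\end{proof}

We call the lattice \eqref{eqn:standard} \emph{exceptional} if it is harmonic, or if it is the Toda chain of Example \ref{ex:Toda}.

\begin{propo}\label{propo:seed}
Every lattice \eqref{eqn:standard} which is not exceptional scatters.
\end{propo}
\begin{proof}
Let first $d=1$, and suppose that the chain does not scatter. Then \eqref{eqn:fourconditions} holds. With $\lambda:=v_3$, the chain therefore agrees up to fourth order with the reference chain having $U=\frac12\mu q^2$ and $v_m=\lambda^{m-2}$. Since $\mu\lambda=0$, the reference chain is exceptional. By Example \ref{ex:Toda} and Theorem \ref{theo:criterion}, it does not scatter.

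If the two chains differ, let $n\geq5$ be the first order at which they do. Their amplitudes $A_n$ differ only in the tree with one vertex, so
\begin{equation}\label{eqn:deviation}
u_n+(v_n-\lambda^{n-2})\,\Pi=0
\end{equation}
at all regular $n$-resonances. These exist by Lemma \ref{lem:exist}, and after a small variation we may assume that all $z_j\neq1$.

Suppose that $\Pi$ were constant near such a resonance. Varying the first three legs with their sum fixed would show that the three vectors $\big(1,v(\kappa_j),z_j/(z_j-1)\big)$, for $j=1,2,3$, are linearly dependent. Since $n\geq5$, this would hold on an open subset of $(\B^\circ)^3$. So the functions $1$, $v$ and $z/(z-1)$ would be linearly dependent on $\B^\circ$. This is impossible, because $v$ is odd under $\omega\mapsto-\omega$, while the other two are even and independent. Hence \eqref{eqn:deviation} forces $u_n=0$ and $v_n=\lambda^{n-2}$, which contradicts the choice of $n$. By analyticity, the chain equals the reference chain and is exceptional.

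Let now $d\geq2$. Setting $z_j^{(i)}=1$ for $i\geq2$ turns a regular resonance of the chain with the same potentials into a regular resonance of the lattice, with the same amplitude. It remains to treat $U=0$ with a Toda potential $V$ and $\lambda\neq0$. By the same restriction we may take $d=2$. Consider the following four pairs $(\ell_j;\Omega_j)$:
\begin{equation}
(1,0;1)\quad,\qquad(0,-1;-1)\quad,\qquad(3,4;5)\quad,\qquad(-4,-3;-5)\quad.
\end{equation}
They sum to zero, satisfy $\Omega_j^2=|\ell_j|^2$, and have distinct velocities $\ell_j/\Omega_j$. By the implicit function theorem, there are resonances with $(k_j,\omega_j)=\varepsilon(\ell_j,\Omega_j)+O(\varepsilon^2)$ for small $\varepsilon>0$.

In the channels $\{1,2\}$, $\{1,3\}$ and $\{1,4\}$, the leading terms of $\Delta$ are $-2\varepsilon^2$, $4\varepsilon^2$ and $-2\varepsilon^2$. So these resonances are regular. By \eqref{eqn:vertices}, the products of the two cubic vertices in these channels are $0$, $144\lambda^2\varepsilon^6$ and $144\lambda^2\varepsilon^6$, up to $O(\varepsilon^7)$. The quartic vertex is $O(\varepsilon^5)$. Hence
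\[
A_4=-36\,\lambda^2\varepsilon^4+O(\varepsilon^5)\quad,
\]
which is non-zero for small $\varepsilon$.
\end{proof}

We can now state the classification. We write $P:=\sum_xp_x$ for the total momentum.

\begin{theo}\label{theo:classification}
Let $d\geq1$, and let $U,V:\R\to\R$ be real-analytic with $U(0)=V(0)=U'(0)=0$, $U''(0)\geq0$ and $V''(0)>0$. Suppose that the lattice \eqref{eqn:standard} is not exceptional. Let $Q$ be a conserved analytic quasi-local quantity. Then, on finitely supported configurations,
\begin{itemize}
\item[(a)] $Q$ is a multiple of $H$ if $U\neq0$,
\item[(b)] $Q$ is a linear combination of $H$ and $P$ if $U=0$.
\end{itemize}
If $U''(0)>0$ or $U=0$, then the same holds for all square-summable conserved quantities. Conversely, every exceptional lattice has a further local conserved quantity.
\end{theo}
\begin{proof}
By Proposition \ref{propo:seed} and Theorem \ref{theo:criterion}, a square-summable conserved quantity without linear term is a multiple of $H$. By \eqref{eqn:linear}, the linear term is $bP$ with $\mu b=0$. It vanishes if $\mu>0$. If $U=0$, then $P$ is conserved and we subtract $bP$. This proves the claim about square-summable quantities. It also proves the claim about analytic quasi-local ones in these two cases, since these are determined by their Taylor series.

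It remains to show that $b=0$ when $Q$ is analytic quasi-local, $\mu=0$ and $U\neq0$. The symbols of $Q$ are continuous, so \eqref{eqn:conserved} holds at $k_1=\dots=k_n=0$. Hence the formal series $\psi(q,p):=\sum_n\frac1{n!}\widehat Q_n(w,\dots,w)$, evaluated on the constant configuration $w=(q,p)$, satisfies
\[
p\,\partial_q\psi-U'(q)\,\partial_p\psi=0\quad.
\]
Setting $p=0$ and using $U'\neq0$ gives $\partial_p\psi(q,0)=0$, so $b=0$. The converse is Example \ref{ex:Toda}.
\end{proof}

\begin{ex}
The $\phi^4$ lattice has $V=\frac12r^2$ and $U=\frac12\mu q^2+gq^4$. For every $d\geq1$, $\mu\geq0$ and $g\neq0$, its energy is its only conserved analytic quasi-local quantity, up to a factor. The same holds for the discrete sine-Gordon lattice, with $U=1-\cos q$.
\end{ex}

\begin{ex}\label{ex:pinnedToda}
Consider the Toda chain with $\lambda\neq0$ and the pinning $U=\frac12\mu q^2$, where $\mu>0$. Since $\mu v_3\neq0$, it scatters by Lemma \ref{lem:four}. Hence no square-summable quantity other than the energy is conserved, not even as a formal power series. The nearly ballistic transport observed in \cite{LS} is therefore not caused by a conservation law in this class. The conserved center-of-mass energy $\frac12(\sum_xp_x)^2+\frac\mu2(\sum_xq_x)^2$ noted there has a constant kernel, which is not square-summable.
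\end{ex}

\begin{rem}\label{rem:number}
For $\mu>0$, the phonon number corresponds to the charge $f=\operatorname{sgn}\omega$. The real frequencies satisfy $\mu\leq\omega^2\leq\mu+4d$. So a real resonance with unequal numbers of positive and negative frequencies has more than $\mu/d$ legs. The phonon number thus passes the test of Proposition \ref{propo:obstruction} for all $n\leq\mu/d$. Theorem \ref{theo:classification} shows that it is nevertheless obstructed at some finite order, for every anharmonic interaction and every strength of the pinning.
\end{rem}

\begin{rem}
For unpinned chains one often takes the stretches $r_x=q_{x+1}-q_x$ as variables. Passing from $r$ to $q$ multiplies the symbols by factors $z_j-1$, which are non-zero almost everywhere on $\Gamma_n$ for $n\geq2$. Only the total stretch $\sum_xr_x$ is lost in this passage. In these variables it has to be added to the list in Theorem \ref{theo:classification} (b).
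\end{rem}

\end{document}
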